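\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Q{{\mathbb Q}}
\def\cH{{\mathcal H}}
\def\cP{{\mathcal P}}
\def\bG{{\mathbf G}}
\def\bN{{\mathbf N}}
\def\bT{{\boldsymbol\Theta}}
\def\sG{{\mathsf G}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[The exactness problem for full group $C^*$-algebras]{Amenability at infinity and the exactness problem for full group $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

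\begin{document}

\begin{abstract}
We construct a finitely generated non-amenable group whose full $C^*$-algebra is exact. This answers in the negative the question, going back to the work of Wassermann and Kirchberg, whether exactness of $C^*(\Gamma)$ characterizes amenability. The group is a limit of hyperbolic Kazhdan groups. Each is obtained from the preceding one by imposing the relations read on randomly labelled complete graphs, just below the critical density. In the limit these relations leave no non-tempered representation without invariant vectors. Our main task is to show that they preserve amenability at infinity. We do so by constructing positive definite kernels, supported in tubes, on the \'etale groupoid formed by all the groups of the sequence.
\end{abstract}
\maketitle

\section*{\textbf{\textsc{Introduction}}}

This paper deals with two questions about a discrete group $\Gamma$ and its full $C^*$-algebra:
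\begin{itemize}
\item[(A)] if $C^*(\Gamma)$ is exact, must $\Gamma$ be amenable?
\item[(B)] if $C^*(\Gamma)$ is locally reflexive, must $\Gamma$ be amenable?
\end{itemize}
Exact $C^*$-algebras are locally reflexive, so a counterexample to (A) is also one to (B).

For the reduced $C^*$-algebra the situation is well understood. It is exact precisely when $\Gamma$ is {\it amenable at infinity}, that is, acts amenably on some compact space \cite{Oza}, and many non-amenable groups have this property. The full $C^*$-algebra behaves differently. Wassermann \cite{Was} showed that it is not exact for a non-abelian free group, and hence for any group containing one. Kirchberg \cite{Kir} answered (A) positively for groups with his factorization property, and the same holds for (B). This covers all residually finite groups (see also \cite[\S 3.7]{BO}). Several neighbouring problems were settled recently. Local reflexivity of $C^*_r(\Gamma)$ does not imply its exactness \cite{ZD}, whereas the local lifting property of $C^*(\Gamma)$, and even weaker conditions, imply that $\Gamma$ is exact \cite{FLZ,Roy}. To our knowledge, (A) and (B) have remained open for general groups. We show that both answers are negative.

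\begin{thm*}
There is a finitely generated non-amenable group $\Gamma$ such that $C^*(\Gamma)$ is exact. More precisely, $\Gamma$ is infinite, torsion-free, has property {\rm (T)}, and
\begin{itemize}
\item[(1)] $\Gamma$ is amenable at infinity;
\item[(2)] $C^*(\Gamma)\cong\C\oplus C^*_r(\Gamma)$.
\end{itemize}
\end{thm*}

The difficulty is to have (1) and (2) together. To obtain (2) we add very dense random relations at infinitely many scales, and adding random relations at infinitely many scales is how Gromov \cite{Gro03} produced groups that fail (1). It is of no help that each intermediate group is exact.

To verify (1) we apply a criterion from Anantharaman-Delaroche's work on exact groupoids \cite{AD}. She characterizes strong amenability at infinity of an \'etale groupoid by the existence of positive definite kernels supported in tubes. For a bundle of groups, this asks for one tube that serves all the fibres. She also points out that a bundle of exact groups, such as those of \cite{HLS}, may fail to have such kernels. We regard our sequence of groups and its limit as a bundle, and we arrange that a kernel can be carried from each fibre to the next {\it without enlarging its tube}. A related notion of uniform exactness is studied by Ozawa in \cite{Oza26}.

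Let us say what is carried along. For a quotient $G\to G'$ we look for a probability measure on the lifts of each $x\in G'$ that varies little with $x$. We find it by proving that, for a suitable metric on $G$, an element of $G'$ of moderate length has only subexponentially many nearly shortest lifts (Proposition \ref{prop:count}).

Several other ingredients have known sources. Quotients by randomly labelled graphs are due to Gromov \cite{Gro03}. Our graphs are complete, so small cancellation theory does not apply to them. We use instead Ollivier's method for random quotients of hyperbolic groups \cite{Oll}, in particular his ordering of relators by multiplicity and his use of a local-to-global theorem. The metric is a Green metric, as in \cite{BHM}. The choice of a nearly maximal configuration in Subsection \ref{subsec:limit} imitates the closure operation of Shelah and Spencer \cite{SS}. The averaging in Lemma \ref{lem:hyp} is the usual proof that hyperbolic groups are exact \cite[\S 5.3]{BO}.

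Section \ref{sec:prel} contains the preliminaries, and Section \ref{sec:limit} shows how amenability at infinity passes to a limit. The quotients are defined in Section \ref{sec:quot}. Section \ref{sec:diag} establishes an inequality for their van Kampen diagrams, whose consequences are drawn in Section \ref{sec:geom}. The theorem is proved in Section \ref{sec:proof}, and Section \ref{sec:open} lists some questions.

\medskip
\noindent{\bf Conventions.} Every group has a finite symmetric generating family $S$, and its quotients are generated by the image of $S$. We write $\abs g$ for the word length and $B_R$ for the ball of radius $R$. The set $\Prob(X)$ of finitely supported probability measures on $X$ carries the $\ell^1$-norm. For $a\in\C G$, $\norm a_r$ is the reduced norm, and $\norm a_0$ is the supremum of $\norm{\pi(a)}$ over the unitary representations $\pi$ without non-zero invariant vectors. The latter can only decrease when we pass to a quotient.

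\section{\textbf{\textsc{Preliminaries}}}\label{sec:prel}

\subsection{Admissible groups}

\begin{defn}
A group is {\it admissible} if it is non-trivial, hyperbolic, has property (T), and is the fundamental group of a finite aspherical $2$-complex.
\end{defn}

Such a group is torsion-free, hence infinite. Random triangular groups of density between $1/3$ and $1/2$ are examples \cite{Zuk,Oll05}. We will use the following facts about an admissible group $G$.
\begin{itemize}
\item[(H1)] A path of length $n$ passes within $O(\log (n+2))$ of every point of a geodesic joining its ends \cite[III.H.1.6]{BH}.
\item[(H2)] For $a\ne1$, the equation $u^{-1}au=b$ has $O(R+1)$ solutions in $B_R$, uniformly in $a$ and $b$. Indeed, centralizers are cyclic and stable lengths are bounded below.
\item[(H3)] There is $C$ such that $\norm f_r\le C(1+R)^C\norm f_2$ for $f$ supported in $B_R$ \cite{dlH}.
\item[(H4)] There is $\kappa\in\Prob(G)$ with $\norm\kappa_0\le1/2$, by property (T).
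\end{itemize}

A finite presentation is {\it triangular} if its relators have length at most $3$. It has {\it isoperimetric constant} $C$ if $\Area(z)\le C\abs z$ for every null word $z$.
\begin{itemize}
\item[(P1)] For every $C$ there are $K$ and $C'$ with the following property. A triangular presentation in which $\Area(z)\le C\abs z$ whenever $\Area(z)\le K$ has isoperimetric constant $C'$ \cite{Gro87,Pap}.
\item[(P2)] If a triangular presentation has isoperimetric constant $C'$, its Cayley graph is hyperbolic with a constant depending only on $C'$ \cite[III.H.2.9]{BH}. Moreover $\pi_2$ of the presentation complex is generated, as a module, by spherical diagrams whose number of triangles is bounded in terms of $C'$.
\item[(P3)] For $G$ hyperbolic and $R$ large, the presentation of $G$ with generators $B_R$ and all the relations of length at most $3$ has an isoperimetric constant independent of $R$.
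\end{itemize}
For the second part of (P2), take a contractible Rips complex \cite[III.$\Gamma$.3.23]{BH}, and send its edges to geodesics and its triangles to minimal diagrams. A $2$-cycle of the Cayley complex bounds in the Rips complex. It is therefore a sum of images of boundaries of tetrahedra, and of spheres comparing a $2$-cell with its image. For (P3), note that these Cayley graphs are uniformly hyperbolic, so Dehn's algorithm reduces the claim to loops of bounded length. Such loops have bounded area by the argument that contracts the Rips complex.

\subsection{Almost split quotients}

\begin{defn}
A quotient $q:G\to G'$ is {\it $(R,\varepsilon)$-split} if there is a map $x\mapsto\sigma_x\in\Prob(q^{-1}(x))$ on $G'$ such that
$$\sigma_{q(g)}=\delta_g\quad(g\in B_R),\qquad \norm{\sigma_xs-\sigma_{xs}}\le\varepsilon\quad(x\in G',\ s\in S).$$
\end{defn}

In particular, $q$ is then injective on $B_R$.

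\begin{lem}\label{lem:split}
Let $q:G\to G'$ be $(R,\varepsilon)$-split.
\begin{itemize}
\item[(i)] If $G'\to G''$ is $(R,\varepsilon')$-split, then $G\to G''$ is $(R,\varepsilon+\varepsilon')$-split.
\item[(ii)] If $\mu\in\Prob(B_L)$, then $\norm{q_*\mu}_r\le\norm\mu_r+L\varepsilon$.
\end{itemize}
\end{lem}

\begin{proof}
For (i), use $x\mapsto\sum_y\sigma'_x(y)\sigma_y$. For (ii), consider the isometry $V:\delta_x\mapsto\sigma_x^{1/2}$ from $\ell^2(G')$ into $\ell^2(G)$. The compression by $V$ of the right translation by $g$ sends $\delta_x$ to $\langle(\sigma_xg)^{1/2},\sigma_{xg}^{1/2}\rangle\delta_{xg}$. This coefficient is within $\abs g\varepsilon$ of $1$. It remains to average over $\mu$.
\end{proof}

\subsection{Averaging}

We denote by $u_A$ the uniform probability measure on a finite set $A$.

\begin{lem}\label{lem:aver}
Let $A_0,\dots,A_{n+1}$ and $A'_1,\dots,A'_n$ be non-empty finite sets such that $A_{i-1}\subset A_i\cap A'_i$ and $A_i\cup A'_i\subset A_{i+1}$ for $1\le i\le n$. Then
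$$\Big\|\frac1n\sum_{i=1}^nu_{A_i}-\frac1n\sum_{i=1}^nu_{A'_i}\Big\|\le\frac4n\log\abs{A_{n+1}}.$$
\end{lem}

\begin{proof}
We have $\|u_{A_i}-u_{A'_i}\|\le2(1-\abs{A_{i-1}}/\abs{A_{i+1}})\le2\log(\abs{A_{i+1}}/\abs{A_{i-1}})$, and the sum telescopes.
\end{proof}

\begin{lem}\label{lem:hyp}
Assume that the Cayley graph of $H$ has $\delta$-slim triangles, and let $n>\delta+1$ be an integer. There are $\xi_x\in\Prob(xB_{4n})$, for $x\in H$, such that $\xi_x=\delta_1$ when $\abs x\le2n$, and
$$\norm{\xi_x-\xi_{xs}}\le\frac4n\log\big(7n\abs{B_{\delta+1}}\big)\qquad(x\in H,\ s\in S).$$
\end{lem}

\begin{proof}
Let $P(y)$ be the set of points at distance $\min(3n,\abs y)$ from $y$ on geodesics from $y$ to $1$. We set $A_i(x)=\bigcup_{y\in xB_i}P(y)$ and $\xi_x=\frac1n\sum_{i=1}^nu_{A_i(x)}$. A point of $A_{n+1}(x)$ other than $1$ is farther than $\delta$ from the geodesic $[x,y]$, where $y$ is the point it comes from. By slimness, $A_{n+1}(x)$ lies within $\delta+1$ of the first $7n$ vertices of a fixed geodesic $[x,1]$. Lemma \ref{lem:aver} applies with $A'_i=A_i(xs)$.
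\end{proof}

\section{\textbf{\textsc{Amenability at infinity of limits}}}\label{sec:limit}

Let $G_0\to G_1\to\cdots$ be surjective homomorphisms, with direct limit $G_\infty$. The disjoint union $\cH$ of the $G_j$, for $j\in\N\cup\{\infty\}$, is a quotient of $(\N\cup\{\infty\})\times G_0$. With the quotient topology it is a Hausdorff \'etale group bundle.

We recall the criterion of \cite[\S 6.4]{AD}. An \'etale groupoid is strongly amenable at infinity if and only if it has continuous positive definite kernels, bounded by $1$ and supported in tubes, that tend to $1$ uniformly on tubes. For $\cH$, a kernel is a function of two elements $x,y$ of the same fibre, and a tube is a set on which $\abs{x^{-1}y}$ is bounded.

\begin{prop}\label{prop:limit}
Assume that each $G_n$ is hyperbolic and that $G_n\to G_{n+1}$ is $(R_n,\varepsilon_n)$-split, where $R_n$ increases to infinity and $\sum\varepsilon_n<\infty$. Then $\cH$ is strongly amenable at infinity. In particular, $G_\infty$ is amenable at infinity and $C^*_r(G_\infty)$ is exact.
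\end{prop}

\begin{proof}
Given $\varepsilon>0$, we choose $n$ with $\sum_{i\ge n}\varepsilon_i\le\varepsilon$. For finite $j\geq n$, let $q_j:G_n\to G_j$ be the quotient map, and let $\sigma^j$ be its $(R_n,\varepsilon)$-splitting obtained by composition. For $g\in G_n$, the measure $\sigma^j_{q_j(g)}$ is independent of $j$ as soon as $R_j\ge\abs g$. This defines a splitting $\sigma^\infty$ of $q_\infty$.

By Lemma \ref{lem:hyp}, there is $\varrho$ such that each $G_j$ with $j\le n$ has measures $\xi^j_x\in\Prob(xB_\varrho)$ with $\|\xi^j_x-\xi^j_{xs}\|\le\varepsilon$. For $n<j\le\infty$ we set
$$\xi^j_x=\sum_{g\in G_n}\sigma^j_x(g)\,(q_j)_*\xi^n_g .$$
This measure is still supported in $xB_\varrho$, and $\|\xi^j_x-\xi^j_{xs}\|\le2\varepsilon$. The kernel equal to $\langle(\xi^j_x)^{1/2},(\xi^j_y)^{1/2}\rangle$ on $G_j\times G_j$ is positive definite. It vanishes when $\abs{x^{-1}y}>2\varrho$, and it differs from $1$ by at most $\varepsilon\abs{x^{-1}y}$. It is continuous because, on the images of two given elements of $G_0$, its value for large $j$ equals its value for $j=\infty$.

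The criterion therefore applies. Amenability at infinity passes to isotropy groups \cite[\S 6.1]{AD} and implies exactness \cite[\S 9.2]{AD}.
\end{proof}

\section{\textbf{\textsc{Quotients by labelled complete graphs}}}\label{sec:quot}

Sections \ref{sec:quot} to \ref{sec:geom} are devoted to the following result.

\begin{thm}\label{thm:step}
Let $G$ be admissible and $0<\eta<1/20$. Let $s_1,\dots,s_M$ be elements of $G$, not necessarily distinct, such that $\mu=\frac1M\sum s_i$ is self-adjoint and $\norm\mu_r<M^{-1/2+\eta}$. Then, for all $R$ and $\varepsilon>0$, the group $G$ has an admissible $(R,\varepsilon)$-split quotient in which $\norm\mu_0\le M^{-1/2+10\eta}$.
\end{thm}

We fix these data and a measure $\kappa$ as in (H4), with support $T$. For a large integer $k$ we set
$$\beta=(\tfrac12-\eta)\log M,\qquad\gamma=\eta\log M,\qquad m=M^{\lfloor(1/2-9\eta)k\rfloor},\qquad J=M^k/m^2 .$$
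Thus
\begin{equation}\label{eq:rates}
\tfrac1k\log m\to\beta-8\gamma,\qquad\tfrac1k\log J\to18\gamma .
\end{equation}

\subsection{The construction}

For each $t\in T$ we take $J$ complete graphs, called {\it cliques}, each on $2m$ vertices $x_1,\dots,x_m,y_1,\dots,y_m$. We also take two bijections
$$\{1,\dots,J\}\times\{1,\dots,m\}^2\to\{1,\dots,M\}^k.$$
Each of them assigns to a clique and a pair $(i,i')$ a word of length $k$ in the letters $s_1,\dots,s_M$. Let $w$ and $w'$ be these two words. The edge from $x_i$ to $y_{i'}$ receives the label $w$. The label $tw'$ goes to the edge from $x_i$ to $x_{i'}$ if $i<i'$, and to the edge from $y_i$ to $y_{i'}$ if $i>i'$. If $i=i'$, the word $w'$ is not used. A reversed edge has the inverse label.

Let $\Theta_k$ be the disjoint union of these $\abs TJ$ cliques, and let $G'_k$ be the quotient of $G$ by the labels of all closed paths of $\Theta_k$. We denote by $w_e\in G$ the label of an edge $e$, oriented as above, and we fix an integer $L$ with $\abs{w_e}\le Lk$.

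\begin{lem}\label{lem:spec}
In $G'_k$ we have $\norm\mu_0^k\le4/m$, whatever the bijections.
\end{lem}

\begin{proof}
The vertices of a clique can be represented by elements of $G'_k$ so that the edge from $v$ to $v'$ has label $v^{-1}v'$. Let $b=\sum x_i\mp\sum y_i$. We fix $t$ and sum the inequality $b^*b\ge0$ in $C^*(G'_k)$ over the corresponding $J$ cliques. There are $Jm$ unused words, so that
$$0\le4Jm+2M^k\re(t\mu^k)\mp2M^k\mu^k .$$
After dividing by $2M^k$ and averaging over $\kappa$, we get $\pm\mu^k\le2/m+\re(\kappa\mu^k)$. Hence $\|\mu^k\|_0\le2/m+\frac12\|\mu^k\|_0$.
\end{proof}

The estimate in Theorem \ref{thm:step} thus holds for large $k$. We have to choose the bijections so that $G'_k$ has the other required properties.

\subsection{The Green metric}

\begin{lem}\label{lem:green}
There are a function $d:G\to[0,\infty)$ and a constant $C$ such that:
\begin{itemize}
\item[(i)] $d$ is symmetric and subadditive, $C^{-1}\abs g-C\le d(g)\le C\abs g$, and $d(s_i)\le\beta+2\gamma$;
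\item[(ii)] $d(g)+d(h)\le d(gh)+C\log(2+\abs{gh})$ whenever $\abs{gh}=\abs g+\abs h$;
\item[(iii)] $\mu^n(g)\le Ce^{-\beta n-d(g)}$ and $\sum_g\mu^n(g)e^{-d(g)}\le Ce^{-\beta n}$ for all $n$.
\end{itemize}
\end{lem}

\begin{proof}
We have $e^\beta\norm\mu_r<1$. Hence $\nu=e^\beta\mu+c\sum_{s\in S}s$ satisfies $\norm\nu_r<1$ for some $c>0$. Let $\sG=\sum_{n\ge0}\nu^n$, a symmetric positive definite function in $\ell^2(G)$, and let $d=-\log(\sG/\sG(1))$.

Cutting paths at their first passage through $g$ gives $\sG(g)\sG(h)\le\sG(1)\sG(gh)$, which is subadditivity. We have $\sG(g)\ge\sG(1)\nu(g)$, which gives both upper bounds in (i). The lower bound holds because $\nu^n(g)\le\norm\nu_r^n$ and $\nu$ has finite support.

For a large constant $C'$, the paths with at most $C'(1+\abs{gh})$ steps account for at least half of $\sG(gh)$. By (H1), each of them meets a ball around $g$ of radius $O(\log(2+\abs{gh}))$. So $\sG(gh)\le2\sum_z\sG(z)\sG(z^{-1}gh)$, where $z$ runs over this ball. This gives (ii), a weak form of Ancona's inequality.

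Finally, (iii) follows from $e^{\beta n}\mu^n\le\sG$ and from $\langle\mu^n,\sG\rangle\le\norm\mu_r^n\norm\sG_2$.
\end{proof}

\subsection{Choice of the labels}

For an edge $e$ and an interval $I\subset\{1,\dots,k\}$, let $e_I$ be the product of the letters of $e$ whose positions are in $I$. These are the {\it subwords} of $e$. We fix a geodesic word for each $g\in G$, and its subwords are called subwords of $g$. The next definition measures how unlikely a set of coincidences among labels is.

\begin{defn}
A {\it scheme} over $g\in G$ with {\it tolerance} $\theta$ consists of a finite set $V$ of vertices of $\Theta_k$, a total order on the edges with both ends in $V$, and a family of disjoint intervals for each such edge. Every interval is marked {\it free} or {\it tied}. For a tied interval $I$ of $e$, one of the following must hold:
\begin{itemize}
\item[(a)] $e_I\in B_\theta v^{\pm1}B_\theta$, where $v$ is a subword of $g$, or of an edge preceding $e$, or a subword of $e$ located before $I$;
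\item[(b)] $e_I^{-1}ae_I\in B_\theta$ for some $a\in B_\theta\setminus\{1\}$.
\end{itemize}
The {\it score} of the scheme is the sum over its intervals of $\beta\abs I\pm d(e_I)$, with the sign $+$ for tied intervals and $-$ for free ones. Its {\it cost} is $\abs V\log m+c(V)\log J$, where $c(V)$ is the number of cliques meeting $V$.
\end{defn}

\begin{lem}\label{lem:random}
Let $C_0=1+\log\abs S$. The bijections can be chosen for all $k$ in such a way that the following holds. For every $n$ there is $\theta_n>0$ such that, for $k$ large, every scheme with at most $n$ vertices, at most $n$ intervals and tolerance $\theta_nk$, over any $g\in G$, satisfies
$$\mathrm{score}\le\mathrm{cost}+C_0\abs g+k/n .$$
\end{lem}

\begin{proof}
We choose the bijections independently and uniformly. By a diagonal argument, it suffices to show that for fixed $n$ the assertion holds with probability tending to $1$. We write $C_n$ for constants independent of $k$, $g$ and $\theta_n$.

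Let us fix $g$, $V$, the order and the marked intervals. Let $X$ be $e^{\rm score}$ if these data form a scheme, and $0$ otherwise. For large $k$, the joint law of the words on the edges inside $V$ is at most twice the law for which all letters are independent and uniform. We work with the latter, and reveal the letters in order.

Given the earlier letters, a free interval multiplies the expectation of $X$ by at most $C$, by the second estimate of Lemma \ref{lem:green} (iii). For a tied interval, (a) and (b) confine $e_I$ to a set determined by the earlier letters. By (H2), this set has at most $C_n(k+\abs g)^2\abs{B_{\theta_nk}}^2$ elements. By the first estimate of Lemma \ref{lem:green} (iii), the factor is at most $C$ times this number.

There are at most $C_nm^vJ^c$ sets $V$ with $v$ vertices that meet $c$ cliques. For each of them there are at most $C_nk^{2n}$ choices of order and marked intervals. The sum of $e^{-\mathrm{cost}-C_0\abs g}X$ over all the data, $g$ included, thus has expectation at most $C_nk^{4n}\abs{B_{\theta_nk}}^{2n}$. For small $\theta_n$ and large $k$ this is less than $e^{k/2n}$, and Markov's inequality concludes the proof.
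\end{proof}

From now on the bijections are fixed as in this lemma.

\section{\textbf{\textsc{An inequality for diagrams}}}\label{sec:diag}

\subsection{Passage to the limit}\label{subsec:limit}

We fix a non-principal ultrafilter on the integers $k$. Limits, and the words ``almost every $k$'', refer to it. Let $\bG$ be the subgroup of the ultrapower of $G$ formed by the $g=(g_k)$ with $\abs{g_k}=O(k)$. We set
$$\ell(g)=\lim\abs{g_k}/k,\qquad D(g)=\lim d(g_k)/k.$$
We call $g$ {\it negligible} if $\ell(g)=0$, or equivalently if $D(g)=0$. By Lemma \ref{lem:green} (ii), $D$ is additive along geodesic words.

The ultraproduct $\bT$ of the $\Theta_k$ is a disjoint union of cliques labelled in $\bG$, and $D(w_e)\le\beta+2\gamma$ for all its edges. Let $\bN$ be the normal subgroup of $\bG$ generated by the labels of its closed paths, and let $\bG'=\bG/\bN$.

A scheme over $g\in\bG$ is a sequence of schemes over the $g_k$, with boundedly many vertices and intervals, and with tolerance $o(k)$. Its {\it excess} is $\lim(\mathrm{score}-\mathrm{cost})/k$. By Lemma \ref{lem:random}, the excess is at most $C_0\ell(g)$. For each $g$ we can therefore {\it choose a scheme whose excess is within $\gamma$ of the supremum}. We denote by $V_g$ its finite set of vertices. For $g=1$ the supremum is $0$, and we choose the empty scheme.

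\subsection{Diagrams}

\begin{defn}
A {\it diagram} is an oriented sphere $\Sigma$ with finitely many holes, whose boundary is divided into finitely many arcs, called {\it sides}. It is equipped with a homomorphism into $\bG$, called the {\it label}, from its fundamental groupoid based at the division points. At most one boundary component is declared {\it outer}. Each of the others, called {\it inner}, is identified with a simple cycle of $\bT$ of length at least $3$, compatibly with the labels. The {\it perimeter} of $\Sigma$ is its number of inner sides.
\end{defn}

A word $g_1\cdots g_n$ is read on the outer component of some diagram if and only if its product is in $\bN$.

Suppose that two inner sides run through the same edge $e$ in opposite directions, and that their ends lying over the origin of $e$ are joined by a simple arc with label $1$. The two sides belong to different components, since the cycles are simple. Cutting along the arc merges these components into one, which reads a closed path of $\bT$ with a backtrack. We remove the backtracks and split what remains into simple cycles. This {\it reduction} lowers the perimeter and does not change the outer word. A diagram is {\it reduced} if it admits no reduction.

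We identify a side with label $h$ with the interval $[0,\ell(h)]$. Its points are represented by prefixes of the geodesic words of the $h_k$. For all the sides over an edge $e$ we use the words of $w_e$, read in the appropriate direction. Subintervals, and arcs between boundary points, then have labels in $\bG$.

\begin{lem}\label{lem:match}
The sides of positive length can be cut into finitely many intervals, called pieces, that are matched in pairs by orientation-reversing isometries. Corresponding points of matched pieces are joined by simple arcs with negligible labels.
\end{lem}

\begin{proof}
We triangulate $\Sigma$, and give an edge with label $h$ the length $\ell(h)$. Each triangle folds isometrically on its sides onto a tripod. Since $G$ is hyperbolic, two points that are identified are joined across the triangle by an arc with negligible label. Starting from a boundary point and following these arcs from triangle to triangle, we obtain a leaf. Leaves are simple and pairwise disjoint.

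Call singular the vertices of the triangulation and the points sent to the centres of the tripods. A leaf can be traced back uniquely from its first singular point, so only finitely many boundary points have a leaf that meets one. On an interval between two such points the leaves travel in parallel. They sweep out intervals of a fixed length on the edges, and no point is covered more than twice. The total length of the edges is finite, so these leaves return to the boundary after finitely many steps. This gives the matching.
\end{proof}

Thus the labels $u,u'$ of two matched pieces satisfy
\begin{equation}\label{eq:match}
u'^{-1}=a^{-1}ub,
\end{equation}
where $a$ and $b$ are negligible and $a$ is the label of a simple arc from the start of the first piece to the end of the second. A piece may be cut further, provided that its partner is cut accordingly. The {\it weight} of a piece with label $u$ is $D(u)$. Matched pieces have the same weight.

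\subsection{The main inequality}

Let $g\in\bG$, and let $\Sigma$ be a diagram in which one outer side has label $g^{-1}$. No such side is required when $g=1$. The other outer sides are called {\it unknown}. An inner side is {\it new} if its edge has an end outside $V_g$. The remaining inner sides and the side labelled $g^{-1}$ are {\it old}. An {\it excursion} is a path of new sides in an inner cycle that starts and ends in $V_g$, and has no other vertex in $V_g$.

Let $p$ be the number of new sides and $z$ the number of excursions. Let $A$ (resp. $B$) be the total weight of the pieces of new sides that are matched with unknown (resp. old) sides.

\begin{prop}\label{prop:main}
If $\Sigma$ is reduced, then $A-B\ge\gamma p+(\beta+2\gamma)z$.
\end{prop}

\begin{proof}
{\it Pieces over the same edge.} Suppose that two matched pieces lie over the same edge $e$. The matching is then the restriction of a reflection of $[0,\ell(w_e)]$ if the two sides have the same direction, and of a translation otherwise. We cut at the centre of a reflection, and into pieces shorter than the amplitude of a non-zero translation. After this, the two intervals either have disjoint interiors or are matched by the identity.

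In the latter case \eqref{eq:match} reads $u^{-1}au=b$. Moreover $a\neq1$. Otherwise, sliding the ends of the arc back to the origin of $e$ would give a reduction.

{\it From pieces to intervals.} For an edge $e$, consider the finitely many points of $[0,\ell(w_e)]$ at which some side over $e$ is cut. Applying (H1) repeatedly, we find increasing positions from $0$ to $k$ at which the partial products of the word of $e$ are negligibly close to these points. Each piece over $e$ thus corresponds to an interval $I\subset\{1,\dots,k\}$, and its label is $e_I^{\pm1}$ up to negligible factors. The intervals of one side form a partition of $\{1,\dots,k\}$. If $w_e$ is negligible, we give each side over $e$ the single interval $\{1,\dots,k\}$, marked free.

{\it Marking.} Let $n_e$ be the number of sides over $e$. We order the edges of the new sides so that $n_e$ is non-increasing. The interval of a piece of a new side is marked tied if its partner is old, and free if its partner is unknown. When both partners are new, exactly one of them is tied. It is the one over the later edge, or, over the same edge, the one whose interval comes later. If the two intervals coincide, either choice will do.

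Each tied interval satisfies (a) or (b), with tolerance $o(k)$. The terms $\pm d(e_I)$ of two new partners cancel in the limit. Hence the sum of $\beta\abs I\pm d(e_I)$ over all new sides, divided by $k$, tends to
\begin{equation}\label{eq:total}
\beta p-A+B .
\end{equation}

{\it Layers.} For $i\ge1$, let $E_i$ be the set of edges of new sides with $n_e\ge i$. It is an initial segment for our order. We extend the chosen scheme over $g$ as follows. We add the ends of the edges of $E_i$ to $V_g$. After the edges inside $V_g$ we list those of $E_i$, each with the marked intervals of its $i$-th side. Any remaining edges come last, with no intervals.

This is a scheme over $g$, so its excess is larger than that of the chosen one by at most $\gamma$. By \eqref{eq:rates}, the limit of the added score divided by $k$ is at most
$$(\beta-8\gamma)v_i+18\gamma c_i+\gamma,$$
where $v_i$ is the number of added vertices and $c_i$ the number of added cliques.

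Let $c$ be the number of inner cycles disjoint from $V_g$, and let $v'$ be their total length. Let $v''$ be the number of passages of the other inner cycles through vertices outside $V_g$. A cycle uses each edge at most once. So a vertex, or a clique, is added for at most as many values of $i$ as there are inner cycles meeting it. It follows that $\sum v_i\le v'+v''$ and $\sum c_i\le c$. At most $p$ of the sets $E_i$ are non-empty. Summing over them and using \eqref{eq:total}, we get
$$\beta p-A+B\le(\beta-8\gamma)(v'+v'')+18\gamma c+\gamma p .$$
Now $p=v'+v''+z$, while $z\le v''$ and $3c\le v'$. Therefore
\begin{align*}
A-B-(\beta+2\gamma)z&\ge\gamma\big(8v'+8v''-2z-18c\big)-\gamma p\\
&\ge\gamma(2v'+6v'')-\gamma p\ge\gamma p .\qedhere
\end{align*}
\end{proof}

When $g=1$ we have $V_g=\emptyset$, so $p$ is the perimeter. For a reduced diagram with outer word $g_1\cdots g_n$, the additivity of $D$ then gives
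\begin{equation}\label{eq:iso}
\gamma p\le A\le D(g_1)+\cdots+D(g_n).
\end{equation}

\section{\textbf{\textsc{Geometry of the quotients}}}\label{sec:geom}

\subsection{Hyperbolicity and asphericity}

Let $\cP_k$ be the triangular presentation of $G'_k$ with generating set $B_{Lk}\subset G$. Its relators are the relations of length at most $3$ in $G$ and the labels of the triangles of $\Theta_k$. Let $\cP$ be the ultraproduct of the $\cP_k$. It is a presentation of $\bG'$.

\begin{prop}\label{prop:geom}
\begin{itemize}
\item[(i)] For almost every $k$, the presentation $\cP_k$ has an isoperimetric constant independent of $k$. The Cayley graph of $G'_k$ with respect to $S$ has $O(k)$-slim triangles.
\item[(ii)] If $g\in\bG$ and $g_k$ is trivial in $G'_k$ for almost every $k$, then $g\in\bN$.
\item[(iii)] Every $g\in\bN\setminus\{1\}$ satisfies $D(g)\ge3\gamma$. For almost every $k$, we have $d\ge2\gamma k$ on the non-trivial elements of the kernel of $G\to G'_k$.
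\item[(iv)] For almost every $k$, the group $G'_k$ is admissible.
\end{itemize}
\end{prop}

\begin{proof}
(i) Let $y$ be a null word for $\cP$, and let $p$ be the least perimeter of a diagram with outer word $y$. Such a diagram is reduced, so $p=O(\abs y)$ by \eqref{eq:iso}.

If $p>0$, then $A>0$. So an inner cycle, of length $j$ say, is joined to an outer side by a simple arc with negligible label. We cut along this arc. The new outer word $y'$ is obtained by splitting one letter of $y$ in two and inserting between them a conjugate of the cycle by a word of two letters. Thus
$$\abs{y'}\le\abs y+j+5,\qquad\Area(y)\le\Area(y')+j,$$
and $y'$ bounds a diagram of perimeter $p-j$. Repeating this, we reach a word of length at most $\abs y+3p$ that is trivial in $\bG$. By (P3), we conclude that $\Area(y)\le C\abs y$, where $C$ does not depend on $y$.

Let $K$ be given by (P1) for this $C$. Suppose that for almost every $k$ there is a word $y_k$ with $C\abs{y_k}<\Area(y_k)\le K$. These words and their van Kampen diagrams have bounded size, so they define a word for $\cP$ that contradicts what we have just proved. The first assertion thus follows from (P1). The second follows from (P2), because the word metric of $\cP_k$ differs by at most $1$ from that of $S$ divided by $Lk$.

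(ii) By (i), the $g_k$ are represented by null words of bounded length and bounded area.

(iii) A reduced diagram with outer word $g\neq1$ has perimeter at least $3$, and we apply \eqref{eq:iso}. The second assertion then follows from (ii).

(iv) Only asphericity remains to be proved. Let $X$ be a finite aspherical $2$-complex with fundamental group $G$. Let $Y_k$ be obtained by coning off each clique along the map $\Theta_k\to X$ given by the labels. It is a finite $2$-complex with fundamental group $G'_k$. Since $X$ is aspherical, $Y_k$ is a homotopy retract of the presentation complex of $\cP_k$. By (P2), $\pi_2(Y_k)$ is generated by spheres made of boundedly many relators of $\cP_k$.

Assume that one of these spheres is essential for almost every $k$. Removing the triangles that come from $\Theta_k$, we get a diagram without outer component. Conversely, such a diagram defines spheres in the $Y_k$, by filling its holes in the cones. A reduction does not change their homotopy classes, because $X$ is aspherical and the cones are contractible. So we may assume that the diagram is reduced. Its perimeter is then $0$, by \eqref{eq:iso}. The spheres lie in $X$, and this is a contradiction.
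\end{proof}

\subsection{Nearly shortest lifts}

For $x\in G'_k$, let $\bar d(x)$ be the minimum of $d$ over the lifts of $x$ to $G$. We denote by $\Lambda(x,t)$ the set of lifts $h$ of $x$ such that $d(h)\le\bar d(x)+t$.

\begin{prop}\label{prop:count}
For every $K>0$ we have
$$\lim\frac1k\max_{\abs x\le Kk}\log\abs{\Lambda(x,\gamma k/2)}=0 .$$
\end{prop}

\begin{proof}
Let $x_k$ realize the maximum, and let $g_k$ be a lift of $x_k$ of length at most $Kk$. This defines $g\in\bG$, and we denote by $x$ its image in $\bG'$. Let $h_k\in\Lambda(x_k,\gamma k/2)$ be arbitrary. Then $h=(h_k)$ belongs to $\bG$, and it is a lift of $x$ by Proposition \ref{prop:geom} (ii). For $y\in\bG'$, let $F(y)$ be the infimum of $D$ over the lifts of $y$ to $\bG$. We have
\begin{equation}\label{eq:near}
D(h)\le F(x)+\gamma/2 .
\end{equation}
We take a reduced diagram with outer word $hg^{-1}$, where the side $h$ is unknown. Its boundary points have well-defined positions in $\bG'$, once the start of $h$ is placed at $1$.

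{\it There is no new side.} Let us consider the increment of $F$ along each piece. Its absolute value is at most the weight of the piece, and matched pieces have opposite increments. The total increment along an inner cycle is $0$. Along an excursion it is at most $\beta+2\gamma$ in absolute value, since the two ends coincide or are joined by an edge of the clique. The total increment along the new sides is therefore at most $(\beta+2\gamma)z$ in absolute value.

It follows that the pieces of $h$ that are matched with new sides have a total increment of at most $B+(\beta+2\gamma)z$. The other pieces of $h$ have total weight $D(h)-A$. By Proposition \ref{prop:main},
$$F(x)\le D(h)-A+B+(\beta+2\gamma)z\le D(h)-\gamma p .$$
Comparing with \eqref{eq:near}, we get $p=0$.

{\it No two pieces of $h$ are matched together.} Otherwise we would have a geodesic factorization $h=h_1h_2h_3$, with $h_2$ not negligible and $h_2a\in\bN$ for some negligible $a$. Then $D(h_2)\ge3\gamma$ by Proposition \ref{prop:geom} (iii). The lift $h_1a^{-1}h_3$ of $x$ would satisfy $D(h_1a^{-1}h_3)\le D(h)-3\gamma$, which contradicts \eqref{eq:near}.

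{\it Counting.} Every piece of $h$ is thus matched with an old side. So $h$ is a finite product of negligible elements and of segments of the geodesic words of $g$ and of the $w_e$, where $e$ has both ends in $V_g$. These finitely many words do not depend on $h$.

Let $Z_{n,k}\subset G$ be the set of products of at most $n$ factors, each being either such a segment at level $k$, read in either direction, or an element of $B_{k/n^2}$. We have $\log\abs{Z_{n,k}}=O(k/n+n\log k)$. If the limit in the statement were positive, then for some $n_0$ and almost every $k$ we could choose $h_k\in\Lambda(x_k,\gamma k/2)$ outside all the $Z_{n,k}$ with $n_0\le n\le\log k$. But we have just shown that, for every sufficiently large fixed $n$, $h_k\in Z_{n,k}$ for almost every $k$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:step}}

By Lemma \ref{lem:spec} and Proposition \ref{prop:geom} (iv), it remains to show that $G\to G'_k$ is $(R,\varepsilon)$-split for almost every $k$.

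We first apply Lemma \ref{lem:hyp} to $G'_k$, with $n=Kk$. Since $\delta=O(k)$, we have $\log\abs{B_{\delta+1}}=O(k)$. So if the integer $K$ is large enough, we obtain for almost every $k$ measures $\xi_x\in\Prob(xB_{4Kk})$ with $\norm{\xi_x-\xi_{xs}}\le\varepsilon/2$.

Next, let $b=1+2\max_{s\in S}d(s)$ and $n'=\lfloor\gamma k/2b\rfloor-1$. For $y\in G'_k$ we set
$$\tau_y=\frac1{n'}\sum_{i=1}^{n'}u_{\Lambda(y,ib)} .$$
We have $\Lambda(y,t)s\subset\Lambda(ys,t+b)$ for all $y$, $t$ and $s\in S$. Lemma \ref{lem:aver}, applied to the sets $\Lambda(y,ib)s$ and $\Lambda(ys,ib)$, gives
$$\norm{\tau_ys-\tau_{ys}}\le\frac4{n'}\log\abs{\Lambda(y,\gamma k/2)}.$$
By Proposition \ref{prop:count}, for almost every $k$ this is at most $\varepsilon/2$ whenever $\abs y\le4Kk$.

Finally, we choose a lift $\tilde v\in G$ of each $v\in G'_k$, with $\tilde1=1$, and we set
$$\sigma_x=\sum_v\xi_x(v)\,\tilde v\,\tau_{v^{-1}x}.$$
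This is a probability measure on the lifts of $x$, and $\norm{\sigma_xs-\sigma_{xs}}\le\varepsilon$. If $x$ is the image of $g\in B_R$, then for almost every $k$ we have $\xi_x=\delta_1$ and, by Proposition \ref{prop:geom} (iii), $\Lambda(x,\gamma k/2)=\{g\}$. Hence $\sigma_x=\delta_g$. \qed

\section{\textbf{\textsc{A non-amenable group with exact full $C^*$-algebra}}}\label{sec:proof}

We first pass from measures to arbitrary elements of the group algebra.

\begin{prop}\label{prop:element}
Let $G$ be admissible, let $a\in\C G$ be self-adjoint, and let $\theta>0$. There is an integer $l\geq1$ such that, for all $R$ and $\varepsilon>0$, the group $G$ has an admissible $(R,\varepsilon)$-split quotient in which
$$\norm a_0\le e^{2\theta}\,\|a^l\|_{\ell^2(G)}^{1/l}.$$
\end{prop}

\begin{proof}
Let $a$ be supported in $B_c$. We choose $0<\eta<1/20$ such that $\abs{B_{cl}}^{10\eta}\le e^{\theta l}$ for all $l$, and we set $f=a^l$. We expand in base $2$ the positive and negative parts of the real and imaginary parts of $f$, and we keep $O(l)$ digits. This gives
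$$f=\sum_{i=1}^pc_i1_{W_i}+f',\qquad\abs{c_i}\abs{W_i}^{1/2}\le\norm f_2,\qquad\norm{f'}_1\le\norm f_2,$$
where $p=O(l)$ and $W_i\subset B_{cl}$. It suffices to find a quotient in which
\begin{equation}\label{eq:W}
\norm{1_{W_i}}_0\le e^{\theta l}\abs{W_i}^{1/2}\qquad(1\le i\le p).
\end{equation}
Indeed, we then have $\norm a_0^l\le(p+1)e^{\theta l}\norm f_2\le e^{2\theta l}\norm f_2$ for large $l$.

If $\abs{W_i}\le e^{2\theta l}$, then \eqref{eq:W} is automatic. Otherwise we set $M_i=\abs{W_i}^2$ and $\mu_i=M_i^{-1}1_{W_i}^*1_{W_i}$. This is a self-adjoint average of $M_i$ group elements. When $l$ is large, (H3) gives $\norm{\mu_i}_r<M_i^{-1/2+\eta}$ for all such $i$. We fix such an $l$.

We now apply Theorem \ref{thm:step} to the $\mu_i$ one after the other. By Lemma \ref{lem:split}, the successive quotients can be chosen so that the remaining strict inequalities persist and the composite is $(R,\varepsilon)$-split. In the last quotient we have
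$$\norm{1_{W_i}}_0=(M_i\norm{\mu_i}_0)^{1/2}\le\abs{W_i}^{1/2+10\eta},$$
and \eqref{eq:W} follows.
\end{proof}

The following statement contains the theorem of the introduction.

\begin{thm}\label{thm:final}
Every admissible group $G_0$ has an infinite torsion-free quotient $\Gamma$ that is amenable at infinity and satisfies $C^*(\Gamma)\cong\C\oplus C^*_r(\Gamma)$. The group $\Gamma$ is not amenable, and $C^*(\Gamma)$ is exact.
\end{thm}

\begin{proof}
Let $(a_n)_{n\ge0}$ list the self-adjoint elements of $\Q(i)[G_0]$, each one infinitely often. Suppose that $G_n$ has been constructed. We apply Proposition \ref{prop:element} to the image of $a_n$ in $\C G_n$, with $\theta=2^{-n}$, and obtain an integer $l_n$. We choose an integer $R_n\geq1$, larger than the previous ones, such that $B_{R_n}$ contains the support of $a_n^{l_n}$. Then we let $G_{n+1}$ be the $(R_n,2^{-n})$-split quotient given by the proposition.

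Let $\Gamma$ be the direct limit. The map $G_n\to\Gamma$ is injective on $B_{R_n}$. So $\Gamma$ is non-trivial. It is torsion-free, as are the $G_n$, and hence infinite. Having property (T), it is not amenable. By Proposition \ref{prop:limit}, it is amenable at infinity and $C^*_r(\Gamma)$ is exact.

The $\ell^2$-norm of $a_n^{l_n}$ is the same in $G_n$ and in $\Gamma$. Hence, in $\Gamma$,
$$\norm{a_n}_0\le e^{2^{1-n}}\|a_n^{l_n}\|_{\ell^2(\Gamma)}^{1/l_n}\le e^{2^{1-n}}\norm{a_n}_r .$$
It follows that $\norm a_0\le\norm a_r$ for every self-adjoint $a\in\C\Gamma$, and then for every $a$. The reverse inequality holds because $\Gamma$ is infinite. If $P\in C^*(\Gamma)$ is the Kazhdan projection, then $(1-P)C^*(\Gamma)$ is the completion of $\C\Gamma$ for $\norm\cdot_0$. Therefore $C^*(\Gamma)=\C P\oplus(1-P)C^*(\Gamma)\cong\C\oplus C^*_r(\Gamma)$, and this algebra is exact.
\end{proof}

\section{\textbf{\textsc{Open questions and comments}}}\label{sec:open}

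\subsection{About the group} By Kirchberg's result, $\Gamma$ does not have the factorization property. Every subgroup $H$ of infinite index is amenable, since the quasi-regular representation on $\ell^2(\Gamma/H)$ has no invariant vector and is therefore tempered. For the same reason $\Gamma$ is not hyperbolic. It is thus not finitely presented, since a finitely presented limit would coincide with some $G_n$. Is there a finitely presented non-amenable group whose full $C^*$-algebra is exact?

\subsection{About property (T)} We used property (T) in Lemma \ref{lem:spec} to absorb the term $\re(\kappa\mu^k)$. We do not know whether (A) has a positive answer for groups with the Haagerup property.

\begin{thebibliography}{99}

\bibitem{AD} C. Anantharaman-Delaroche, {\it Groupoid exactness and the weak containment problem}, arXiv:1605.05117 (revised version).

\bibitem{BHM} S. Blach\`ere, P. Ha\"issinsky, P. Mathieu, {\it Harmonic measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

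\bibitem{BH} M. R. Bridson, A. Haefliger, {\it Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BO} N. P. Brown, N. Ozawa, {\it $C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{FLZ} B. Fu, K. Li, J. Zhang, {\it Quasi-locality and weak containment for Roe algebras}, arXiv:2611.21255.

\bibitem{Gro87} M. Gromov, {\it Hyperbolic groups}, in Essays in group theory, MSRI Publ. 8, Springer, 1987.

\bibitem{Gro03} M. Gromov, {\it Random walk in random groups}, Geom. Funct. Anal. 13 (2003).

\bibitem{dlH} P. de la Harpe, {\it Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris 307 (1988).

\bibitem{HLS} N. Higson, V. Lafforgue, G. Skandalis, {\it Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. 12 (2002).

\bibitem{Kir} E. Kirchberg, {\it On non-semisplit extensions, tensor products and exactness of group $C^*$-algebras}, Invent. Math. 112 (1993).

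\bibitem{Oll} Y. Ollivier, {\it Sharp phase transition theorems for hyperbolicity of random groups}, Geom. Funct. Anal. 14 (2004).

\bibitem{Oll05} Y. Ollivier, {\it A January 2005 invitation to random groups}, Ensaios Mat. 10, 2005.

\bibitem{Oza} N. Ozawa, {\it Amenable actions and exactness for discrete groups}, C. R. Acad. Sci. Paris 330 (2000).

\bibitem{Oza26} N. Ozawa, {\it Uniform amenability at infinity}, arXiv:2604.22412.

\bibitem{Pap} P. Papasoglu, {\it An algorithm detecting hyperbolic groups}, in Geometric and computational perspectives on infinite groups, DIMACS Ser. 25, Amer. Math. Soc., 1996.

\bibitem{Roy} J. Roydor, {\it On local embeddability into $C^*(\mathbb F_\infty)$}, arXiv:2611.32364.

\bibitem{SS} S. Shelah, J. Spencer, {\it Zero-one laws for sparse random graphs}, J. Amer. Math. Soc. 1 (1988).

\bibitem{Was} S. Wassermann, {\it On tensor products of certain group $C^*$-algebras}, J. Funct. Anal. 23 (1976).

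\bibitem{ZD} Y. Zhao, Z. Dong, {\it A locally reflexive and nonexact reduced group $C^*$-algebra}, arXiv:2612.04945.

\bibitem{Zuk} A. \.Zuk, {\it Property {\rm (T)} and Kazhdan constants for discrete groups}, Geom. Funct. Anal. 13 (2003).

\end{thebibliography}

\end{document}
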